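\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[british]{babel}
\usepackage[margin=2cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\rmG}{\mathrm{G}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Hol}{\mathrm{Hol}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\lm}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fd}{\mathfrak{d}}
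\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Compact strong $\rmG_2$-structures with torsion and full holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that infinitely many compact simply connected $7$-manifolds carry a $\rmG_2$-structure with closed, non-zero, totally skew-symmetric torsion whose characteristic connection $\nabla^T$ has holonomy equal to $\rmG_2$. For these structures $\nabla^T$ is not Ricci flat, and both the scalar torsion and the Lee form are non-zero. The manifolds are quotients of $S^3\times S^3\times S^3$ by free actions of a $2$-torus. We first obtain explicit structures with holonomy $\mathbb T^2$ by reduction of Courant algebroids. We then let the torus action vary through irrational actions and show that solutions with holonomy $\rmG_2$ bifurcate from this family.
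\end{abstract}

\tableofcontents

\section{Introduction}

A $\rmG_2$-structure $\vp$ is a \emph{strong $\rmG_2T$-structure} if it is preserved by a connection $\nabla^T$ whose torsion $T_\vp$ is a closed $3$-form. Such structures are the $7$-dimensional counterpart of pluriclosed metrics with vanishing Bismut Ricci form. They are steady generalised Ricci solitons \cite{IS,KS}, and they describe the internal spaces of supersymmetric $\mathrm{AdS}_3$ string backgrounds with closed flux \cite{BGP}. When $T_\vp=0$, compact examples with holonomy $\rmG_2$ go back to Joyce \cite{Joyce}. The aim of this paper is to show that compact examples with holonomy $\rmG_2$ also exist when $T_\vp\neq0$.

Fino and Fowdar \cite{FF1} proved that the Ricci tensor $\Ric^T$ of $\nabla^T$ vanishes precisely when the Lee form $\theta$ is $\nabla^T$-parallel, and they found the first examples with $\Ric^T\neq0$. Those examples are incomplete. Recently they constructed two complete ones on $\R\times S^3\times S^3$ \cite{FF2}. Compact examples with $T_\vp\neq0$ are scarce. The homogeneous ones are covered by $S^3\times\mathbb T^4$ or $S^3\times S^3\times S^1$ \cite{FMR}, and there is the product of $S^3$ with a K3 surface. One can also multiply a circle with a compact Bismut--Hermitian--Einstein threefold, such as those found in \cite{ALL,PR}. As far as we know, every compact example with $T_\vp\ne0$ in the literature has a $\nabla^T$-parallel vector field on a finite cover, so its restricted holonomy lies in $\SU(3)$.

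\smallskip
\textbf{Main results.}

\begin{theorem}\label{thm:main}
There are compact simply connected $7$-manifolds, of infinitely many diffeomorphism types, which admit a strong $\rmG_2T$-structure such that:
\begin{enumerate}
\item $\Hol(\nabla^T)=\rmG_2$;
\item $\tau_0$ is a non-zero constant, so that $T_\vp\neq0$, and $\theta$ is exact and not identically zero;
\item $\Ric^T\neq0$.
\end{enumerate}
Each of them is the quotient of $S^3\times S^3\times S^3$ by a free linear action of $\mathbb T^2$.
\end{theorem}

The steps of the proof are as follows.
\begin{itemize}
\item In Section \ref{sec:quotients} we give, for each integer $j\geq2$, a family of actions of $\R^2$ on $\SU(2)^3$ depending on a real parameter $t$. For a dense set of $t$, containing $0$, the action is a free torus action. The quotient then has an explicit strong $\rmG_2T$-structure with holonomy $\mathbb T^2$ (Proposition \ref{prop:explicit}).
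\item In Section \ref{sec:linear} we identify the linearised equations with a Dirac operator whose spectrum can be computed. In a suitable symmetry class, a simple eigenvalue crosses zero at $t=0$.
\item In Section \ref{sec:bifurcation} we obtain a branch of new solutions (Theorem \ref{thm:branch}). The analysis is done on $\SU(2)^3$, where it makes sense for every small $t$.
\item In Section \ref{sec:holonomy} we show that the holonomy along this branch is all of $\rmG_2$.
\end{itemize}

Several ingredients are known. The explicit structures are the geometries of asymmetrically gauged Wess--Zumino--Witten models. They are related to the supersymmetric cosets of \cite{KaSu,GR}, and we describe them by Courant reduction \cite{BCG,SV}. Our functional is a spinorial form of the superpotential of three-dimensional heterotic supergravity \cite{OLMS}. The operator that we diagonalise is Kostant's cubic Dirac operator \cite{Kostant}. Solving for a real parameter and then passing to rational values is familiar from Sasaki--Einstein geometry \cite{GMSW}.

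\section{Preliminaries on $\rmG_2T$-structures and generalised metrics}\label{sec:prelim}

\subsection{Background on $\rmG_2T$-structures}

Let $\tau_0,\dots,\tau_3$ be the torsion forms of $\vp$, as in \cite{Bryant,FF1}, and let $\theta=4\tau_1$. By \cite{FI}, a connection preserving $\vp$ with totally skew-symmetric torsion exists if and only if $\tau_2=0$. It is then unique, and
\[
T_\vp=\tfrac16\tau_0\vp+*(\tau_1\wedge\vp)-\tau_3 .
\]
We shall use the following result.

\begin{theorem}[{\cite[\S3]{FF1}}]\label{thm:FF}
A strong $\rmG_2T$-structure has $\Ric^T=0$ if and only if $\nabla^T\theta=0$.
\end{theorem}

Let $S\cong\R^8$ be an irreducible real Clifford module of $\R^7$. Clifford multiplication $\ga(x)=x\,\cdot$ is skew-symmetric and satisfies $\ga(x)^2=-|x|^2$. A unit spinor $\hat\ep$ has stabiliser $\rmG_2$, and $x\mapsto x\cdot\hat\ep$ is an isometry $\R^7\to\hat\ep^{\perp}$. If $\vp$ is the associated $3$-form then $\vp\cdot\hat\ep=\pm7\hat\ep$, $*(x\wedge\vp)\cdot\hat\ep=\pm4x\cdot\hat\ep$ and $\Lambda^3_{27}\cdot\hat\ep=0$. The signs depend only on conventions. Hence
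\begin{equation}\label{eq:Tspinor}
T_\vp\cdot\hat\ep=\pm\tfrac76\tau_0\hat\ep\pm\theta\cdot\hat\ep .
\end{equation}

\subsection{Background on generalised metrics}

We refer to \cite{GFS} for the following facts. Let $E$ be an exact Courant algebroid over a compact manifold $M^7$, with pairing $\ip{\cdot,\cdot}$ and Dorfman bracket $[\cdot,\cdot]$. We write $\pa_e$ for the vector field given by the anchor of $e$. A generalised metric is a positive definite subbundle $V_+\subset E$ of rank $7$, and we put $V_-=V_+^\perp$. It determines a metric $g$, a closed $3$-form $H$ and an isomorphism $E\cong TM\oplus T^*M$ under which
\begin{gather*}
\ip{X+\xi,X+\xi}=\xi(X),\qquad V_\pm=\{X\pm X^\flat\},\\
[X+\xi,Y+\eta]=[X,Y]+\mathcal L_X\eta-i_Yd\xi+i_Yi_XH .
\end{gather*}
Let $e_a$ and $e_{\bar a}$ be local orthonormal frames of $V_+$ and $V_-$. Repeated indices are summed. The quantities $C_{ABC}=\ip{[e_A,e_B],e_C}$ are totally skew-symmetric. For $e_a=X_a+X_a^\flat$ and $e_{\bar a}=X_a-X_a^\flat$, the Koszul formula gives
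\begin{equation}\label{eq:C}
C_{abc}=\Gamma_{abc}+\Gamma_{bca}+\Gamma_{cab}+\tfrac12H_{abc},\qquad C_{\bar abc}=\Gamma_{abc}+\tfrac12H_{abc},
\end{equation}
where $\Gamma_{abc}=g(\nabla^g_{X_a}X_b,X_c)$. Thus $\nabla_{\bar a}e_b=C_{\bar abc}e_c$ is the metric connection on $V_+\cong TM$ with torsion $H$.

Suppose that $V_+$ is spin, and write $\ga_a=\ga(e_a)$. For a spinor $\ep$ we have $\nabla_{\bar b}\ep=\pa_{e_{\bar b}}\ep+\frac14C_{\bar bcd}\ga_c\ga_d\ep$. We define
\begin{equation}\label{eq:wJ}
w(\ep)=\ip{\ep,\ga_a\pa_{e_a}\ep}+\tfrac1{12}C_{abc}\ip{\ep,\ga_a\ga_b\ga_c\ep},\qquad
J_{a\bar b}=\ip{\ep,\ga_a\nabla_{\bar b}\ep}.
\end{equation}

\begin{lemma}\label{lem:frame}
The function $w(\ep)$ does not depend on the frame, and $w(f\ep)=f^2w(\ep)$ for every function $f$. This holds for a positive definite spin subbundle of rank $7$ in any Courant algebroid.
\end{lemma}

\begin{proof}
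It suffices to consider a change of frame $O$ with $O=1$ at the given point. Put $o_{abc}=\pa_{e_a}O_{bc}$. Then $C_{abc}$ increases by $o_{abc}+o_{bca}+o_{cab}$, while the derivative of the components of $\ep$ decreases by $\frac14o_{abc}\ga_b\ga_c\ep$. These two changes cancel in $w$, because $\ip{\ep,\ga_a\ep}=0$. The latter identity also gives the second claim.
\end{proof}

Fix a positive density $\mu$ on $M$. The symmetric operator with $\int\ip{\ep,D\ep}\mu=\int w(\ep)\mu$ is
\begin{equation}\label{eq:D}
D=\ga_a\big(\pa_{e_a}+\tfrac12\operatorname{div}_\mu\pa_{e_a}\big)+\tfrac1{12}C_{abc}\ga_a\ga_b\ga_c .
\end{equation}

\begin{proposition}\label{prop:variational}
Let $\ep$ be a spinor and let $\lm\in\R$.
\begin{enumerate}
\item If $\ep$ has no zeros and $J=0$, then $\hat\ep=\ep/|\ep|$ defines a strong $\rmG_2T$-structure with $\nabla^T=\nabla$.
\item If in addition $D\ep=\lm\ep$, and $f$ is defined by $e^{-f}\vol_g=|\ep|^2\mu$, then $\tau_0=\pm\frac{12}7\lm$ and $\theta=\pm df$.
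\item For every $\ep$, $\lm$ and every section $\eta$ of $E$,
\begin{equation}\label{eq:noether}
\int_M J_{a\bar b}\ip{[\eta,e_a],e_{\bar b}}\,\mu=\int_M\ip{(D-\lm)\ep,\ep_\eta}\,\mu,
\end{equation}
where $\ep_\eta$ is a first order differential expression in $\eta$, $\ep$ and $V_+$ which is linear in $\eta$.
\end{enumerate}
\end{proposition}

\begin{proof}
1. The spinors $\ga_a\ep$ span $\ep^\perp$. So $J=0$ says that $\nabla\ep$ is proportional to $\ep$, that is, $\nabla\hat\ep=0$.

2. By Lemma \ref{lem:frame} we may replace $(\ep,\mu)$ by $(e^{-f/2}\hat\ep,\vol_g)$. By \eqref{eq:C} the operator then becomes $D=D^g+\frac14H$, where $D^g$ is the Riemannian Dirac operator. From $\nabla\hat\ep=0$ we get $D^g\hat\ep=-\frac34H\cdot\hat\ep$. Thus $(H+df)\cdot\hat\ep=-2\lm\hat\ep$, and we compare with \eqref{eq:Tspinor}.

3. Consider $W=\int(w(\ep)-\lm|\ep|^2)\mu$. Vary $V_+$ by $\delta e_a=Y_{a\bar b}e_{\bar b}$, keeping the components of $\ep$ fixed. No derivative of $Y$ occurs in $\delta C_{abc}$, since $V_+\perp V_-$. Hence $\delta w=Y_{a\bar b}J_{a\bar b}$. A variation of $\ep$ alone changes $W$ by $2\int\ip{(D-\lm)\ep,\delta\ep}\mu$.

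By Lemma \ref{lem:frame}, $W$ depends only on $V_+$ and the spinor half-density $\ep\sqrt\mu$. It is therefore invariant under the automorphisms of $E$ generated by $[\eta,\cdot]$. Differentiate along this flow. The $V_-$-component of $[\eta,e_a]$ gives the left hand side of \eqref{eq:noether}. The $V_+$-component is a rotation of the frame, which we absorb into $\delta\ep$. This gives the right hand side.
\end{proof}

\section{Torus quotients of $S^3\times S^3\times S^3$}\label{sec:quotients}

From now on we fix an integer $j\geq2$ and put
\[
N=1+\tfrac12j(j+1).
\]
The real parameter $t$ is always assumed to be small, depending on $j$.

\subsection{A family of actions}

Write $t=m/n$ with $n>0$, and set $u=n+jm$ and $v=Nu-n$. Consider the following linear forms in $(X,Y)\in\R^2$:
\begin{equation}\label{eq:weights}
\begin{aligned}
x_1&=(n+m)X, & x_2&=(2N-1)\big(Y-(u+v)X\big), & x_3&=Y-uX,\\
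y_1&=(n-m)X, & y_2&=Y, & y_3&=-(2N+1)(Y-vX).
\end{aligned}
\end{equation}
We let $\R^2$ act on the $i$-th factor $S^3\subset\C^2$ of $G=\SU(2)^3$ with weights $(x_i,y_i)$. Up to rescaling $X$, this action depends only on $t$. Put $l_i=x_i+y_i$, $r_i=y_i-x_i$ and
\[
\al_1=\frac{n^2-m^2}{uv}=\frac{1-t^2}{(1+jt)(N(1+jt)-1)},\qquad \al_2=2N-1,\qquad \al_3=2N+1 .
\]
Substitution gives
\begin{equation}\label{eq:relations}
l_1+l_2+l_3=0,\qquad 2l_2+jr_1+r_2+r_3=0,\qquad \sum_i\frac{l_i^2-r_i^2}{\al_i}=4\sum_i\frac{x_iy_i}{\al_i}=0 .
\end{equation}
Note also that $\al_1(0)=2/(j(j+1))$ and $\al_1'(0)\neq0$.

\begin{definition}
We call $t$ \emph{admissible} if $t=m/n$, where $m$ and $n>0$ are coprime integers and $m$ is divisible by
\[
N_0=(4N^2-1)(j^2-1)\big(N(j+1)-1\big)\big(N(j-1)+1\big).
\]
\end{definition}

The admissible values are dense, and $t=0/1$ is one of them.

\begin{lemma}\label{lem:topology}
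If $t$ is admissible, then \eqref{eq:weights} defines a free action of $\mathbb T^2$. The quotient $M_t$ is simply connected, $H^4(M_t;\Z)\cong\Z$, and $p_1(M_t)$ is a non-zero multiple of $8N$.
\end{lemma}

\begin{proof}
Put $B=Y^2-(u+v)XY$. Then
\[
x_1y_1=(n^2-m^2)X^2,\qquad x_2y_2=(2N-1)B,\qquad x_3y_3=-(2N+1)(B+uvX^2).
\]
Let $\ell$ be a prime dividing $n^2-m^2$. It divides neither $m$ nor $n$, so it does not divide $N_0$. Modulo $\ell$ we have $m\equiv\pm n$, so $u\equiv(1\pm j)n$ and $v\equiv(N(1\pm j)-1)n$ are non-zero. Hence $n^2-m^2$ is coprime to $(4N^2-1)uv$. Therefore the $2\times 2$ minors of the three forms $x_iy_i$, written in the basis $X^2,B$, are coprime. So these forms span $\Z X^2\oplus\Z B$.

An element of $\mathbb T^2$ of prime order $\ell$ with a fixed point would give a common zero of the $x_iy_i$ in $\mathbb F_\ell^2\setminus\{0\}$. Since $X^2$ and $B$ have no such zero, the action is free. The quotient is simply connected because $G$ is simply connected and $\mathbb T^2$ is connected.

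The spectral sequence of $G\to M_t\to B\mathbb T^2$ identifies $H^4(M_t;\Z)$ with the integral quadratic forms in $X,Y$ modulo the $x_iy_i$. Thus $H^4(M_t;\Z)=\Z\,XY$, with $X^2=0$ and $Y^2=(u+v)XY$. The tangent bundle is stably the sum of the six line bundles with classes $x_i,y_i$. Hence
\[
p_1(M_t)=\sum_i(x_i^2+y_i^2)=8N(u-Nv)\,XY .
\]
Finally, $(u-Nv)/n=(1+jt)(1-N^2)+N$ is non-zero for small $t$.
\end{proof}

In particular, the action of $\R^2$ is locally free for all small real $t$.

\subsection{Generalised metrics on the quotients}

Let $E^i_1,E^i_2,E^i_3$ be a basis of the $i$-th summand of $\fg=\mathfrak{su}(2)^3$, with $[E^i_1,E^i_2]=E^i_3$ cyclically and $E^i_3=\frac12\operatorname{diag}(\sqrt{-1},-\sqrt{-1})$. Give $\fg$ the invariant metric for which the $\sqrt{\al_i}E^i_k$ are orthonormal. Let $\fd=\fg\oplus\bar\fg$ be the Lie algebra of $G\times G$, with the metric reversed on the second copy $\bar\fg$. It acts on functions on $G$ by
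\[
\pa_{(x,\bar x)}F(g)=\tfrac{d}{ds}\big|_{s=0}F(e^{-s\bar x}ge^{sx}).
\]
The bundle $G\times\fd$ is an exact Courant algebroid \cite{LM}, with bracket
\begin{equation}\label{eq:bracket}
\ip{[e,e'],e''}=\ip{[e,e']_\fd,e''}+\ip{\pa_ee',e''}-\ip{\pa_{e'}e,e''}+\ip{\pa_{e''}e,e'} .
\end{equation}
The action \eqref{eq:weights} is that of the abelian subalgebra
\[
\fk=\Big\{\Big(\sum l_iE^i_3,\ \sum r_iE^i_3\Big):(X,Y)\in\R^2\Big\}\subset\fd .
\]
By \eqref{eq:relations}, $\fk$ is isotropic. Its projection to $\fg$ is the plane $\{\sum l_iE_3^i:\sum l_i=0\}$, so both projections of $\fk$ are $2$-dimensional. Let $\fm_+\subset\fg$ and $\fm_-\subset\bar\fg$ be their orthogonal complements. Then $\fk^\perp=\fk\oplus\fm_+\oplus\fm_-$.

Put $\lm=\frac12\sqrt{\al_1+\al_2+\al_3}$. As orthonormal basis $(e_a)$ of $\fm_+$ we take
\[
p_i=\sqrt{\al_i}E^i_1,\qquad q_i=\sqrt{\al_i}E^i_2,\qquad \xi=\frac1{2\lm}\sum_i\al_iE^i_3 .
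\]
As basis $(e_{\bar a})$ of $\fm_-$ we take the corresponding $\bar p_i,\bar q_i$, together with a unit vector $\bar\xi$ in the Cartan subalgebra which depends smoothly on $t$. These bases identify $\fm_\pm$ with $\R^7$ for all $t$. We abbreviate $\pa_a=\pa_{e_a}$ and $\pa_{\bar a}=\pa_{e_{\bar a}}$.

The kernel of the anchor is isotropic, and $\fk$ acts locally freely. So the anchor is injective on $\fk\oplus\fm_\pm$, and a dimension count gives
\begin{equation}\label{eq:transverse}
TG=\pa(\fk)\oplus\pa(\fm_+)=\pa(\fk)\oplus\pa(\fm_-).
\end{equation}

\textbf{Spinors.} The operators $\ga(p_i)\ga(q_i)\ga(\xi)$ are three commuting involutions. We choose the Clifford module $S$ of $\fm_+$ so that their product is $1$. Their common fixed space $S_0$ is then $2$-dimensional.

The maximal torus $\mathbb T^6\subset G\times G$ acts on $\fm_\pm$. It also acts on $S$: the element $E^i_3\in\fg$ acts by $\frac12\ga(p_i)\ga(q_i)$, and the second copy of $G$ acts trivially. We write weights as $(w;\bar w)\in\R^3\times\R^3$, where $E_3^i\in\fg$ acts by $\sqrt{-1}w_i$, and similarly for $\bar\fg$. The weights of $S\otimes\C$ are the eight vectors $(\pm\frac12,\pm\frac12,\pm\frac12;0)$. Put
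\[
\rho=(\tfrac12,\tfrac12,\tfrac12;0,0,0),\qquad \chi=(-\tfrac12,\tfrac32,-\tfrac12;j,1,1).
\]
The weights of $S_0\otimes\C$ are $\pm\rho$. Let $U\subset\mathbb T^6$ be the common kernel of the characters $\rho$ and $\chi$. A weight vector is fixed by $U$ exactly when its weight lies in $\Z\rho+\Z\chi$. By \eqref{eq:relations}, $\fk$ lies in the Lie algebra of $U$ \emph{for every} $t$.

Let $\iota$ be conjugation by $\exp(\pi\sum_iE^i_1)$. It acts on $G$ and on both summands of $\fd$. It fixes $p_i,\bar p_i$ and reverses $q_i,\bar q_i,\xi,\bar\xi$. We let it act on $S$ by the involution $\ga(\xi)\ga(q_1)\ga(q_2)\ga(q_3)$. This preserves $S_0$ and anticommutes with the complex structure $\ga(\xi)$ of $S_0$. So it fixes a unit spinor $\ep_0\in S_0$, unique up to sign.

We write $\fg_2\subset\mathfrak{so}(\fm_+)$ for the stabiliser of $\ep_0$. The image $\ft$ of $\fk$ in $\mathfrak{so}(\fm_+)$ rotates the three planes $P_i=\operatorname{span}(p_i,q_i)$ by angles with sum zero. It is a Cartan subalgebra of $\fg_2$, and it does not depend on $t$.

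\begin{definition}
A function on $G$ with values in a tensor product of copies of $\fm_\pm$ and $S$ is \emph{invariant} if it is fixed by $U$ and by $\iota$, acting on both the argument and the values.
\end{definition}

In our bases this condition does not depend on $t$.

\textbf{Deformations.} Let $h=(h_{a\bar b})$ be an invariant function with values in $\fm_+\otimes\fm_-$. Define a skew-symmetric endomorphism $\hat h$ of $\fm_+\oplus\fm_-$ by $\hat he_a=h_{a\bar b}e_{\bar b}$ and $\hat he_{\bar b}=h_{a\bar b}e_a$. Put $R=\exp\hat h$ and $Z_A=\pa_{Re_A}$. By \eqref{eq:bracket}, the frame $(Re_A)$ has
\begin{equation}\label{eq:Ch}
C_{ABC}=\ip{[Re_A,Re_B]_\fd,Re_C}+\sum_{\text{cyclic}}\ip{(Z_AR)e_B,Re_C}.
\end{equation}
Using this frame and the Haar measure, \eqref{eq:wJ} and \eqref{eq:D} define $J$ and an operator $D_{t,h}$ for functions $\ep:G\to S$. They preserve invariance, and they make sense for all small real $t$. We also define an $\mathfrak{so}(\fm_+)$-valued $1$-form $\omega$ on $G$ by
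\begin{equation}\label{eq:omega}
\omega(Z_{\bar b})e_c=C_{\bar bcd}e_d,\qquad \omega(\pa_\kappa)=\ad_\kappa|_{\fm_+}\quad(\kappa\in\fk).
\end{equation}
By \eqref{eq:transverse}, this determines $\omega$ when $h$ is small.

Now let $t$ be admissible, and let $K\subset U$ be the torus with Lie algebra $\fk$. It acts on $G$ through the free action of Lemma \ref{lem:topology}. The kernel is finite and central in $G\times G$, and it acts trivially on $S$ because $\rho|_K=1$. Reduction by the isotropic subalgebra $\fk$ \cite[Theorem 3.3]{BCG} gives an exact Courant algebroid
\[
E_t=(G\times\fk^\perp/\fk)/K\longrightarrow M_t ,
\]
whose bracket is computed by \eqref{eq:bracket} on $K$-invariant sections. The subbundle $R\fm_+$ descends to a generalised metric on $E_t$, with spinor bundle $(G\times S)/K$.

The frame $(Re_A)$ differs locally from a $K$-invariant frame by a $K$-valued change of frame. So, by Lemma \ref{lem:frame} and the tensoriality of $J$, the objects $D_{t,h}$ and $J$ restrict on invariant spinors to those of Section \ref{sec:prelim} on $M_t$. Here $\mu$ is the push-forward of the Haar measure. Likewise, $d+\omega$ is the pull-back of $\nabla$ to $G$.

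\subsection{Explicit examples}

\begin{proposition}\label{prop:explicit}
For $h=0$ and $\ep=\ep_0$ we have $J=0$ and $D_{t,0}\ep_0=\lm\ep_0$. The form $\omega$ takes values in $\ft$, and its curvature spans $\ft$ at every point. In particular, for admissible $t$ the manifold $M_t$ has a strong $\rmG_2T$-structure with $\Hol(\nabla^T)=\mathbb T^2$.
\end{proposition}

\begin{proof}
The ideals $\fg$ and $\bar\fg$ commute and are orthogonal. So $C_{\bar bcd}=0$, which gives $J=0$ and shows that $\omega$ takes values in $\ft$. Up to skew-symmetry, the only non-zero $C_{abc}$ are $\ip{[p_i,q_i],\xi}=\al_i/2\lm$. Hence $D_{t,0}=\sum_i\al_i/4\lm=\lm$ on constant functions with values in $S_0$.

For $\bar x,\bar y\in\fm_-$ the curvature is $\Omega(\pa_{\bar x},\pa_{\bar y})=-\omega(\pa_{[\bar x,\bar y]})$. At each point the map $\bar\fg\to\ft$, $\bar z\mapsto\omega(\pa_{\bar z})$, is onto with kernel $\fm_-$. Since $\fm_-+[\fm_-,\fm_-]=\bar\fg$, the curvature spans $\ft$.
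\end{proof}

\section{Infinitesimal deformations}\label{sec:linear}

In this section $D=D_{t,0}$. It involves only left-invariant vector fields, and we let it act also on $S\otimes\fm_-$-valued functions, componentwise. It commutes with $\mathbb T^6$, with $\iota$ and with the $\pa_{\bar b}$.

\subsection{The spectrum of the Dirac operator}

By the Peter--Weyl theorem, $L^2(G;\C)$ is the sum of the spaces $V_{\mathbf j}\otimes V_{\mathbf j}$. Here $\mathbf j=(j_1,j_2,j_3)$ is a triple of spins, $\fg$ acts on the first factor and $\bar\fg$ acts on the second. Put
\[
L_i=\pa_{E^i_3}+\tfrac12\ga(p_i)\ga(q_i),\qquad D_i=\ga(p_i)\pa_{p_i}+\ga(q_i)\pa_{q_i}.
\]
Then $L_i=\sqrt{-1}w_i$ on vectors of weight $(w;\bar w)$, and
\begin{equation}\label{eq:Dsplit}
D=D_1+D_2+D_3+\frac{\ga(\xi)}{2\lm}\sum_i\al_iL_i .
\end{equation}
The four summands anticommute. From $[p_i,q_i]=\al_iE_3^i$ we get $D_i^2=\al_i\big((j_i+\frac12)^2-w_i^2\big)$. We thus recover Kostant's formula in this case:
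\begin{equation}\label{eq:Dsquare}
D^2-\lm^2=\sum_i\al_ij_i(j_i+1)-Q(w),\qquad Q(w)=\frac1{4\lm^2}\sum_{i<k}\al_i\al_k(w_i-w_k)^2 .
\end{equation}

We record two consequences. First, $D^2$ is a polynomial in the Casimir operators and the differences $L_i-L_k$. Since $\ft$ annihilates $\ep_0$, it follows that $D^2$ preserves functions with values in $\ep_0^\perp$.

Second, on invariant functions the derivatives along $\fk$ are algebraic operators. By \eqref{eq:transverse}, on such functions each of
\[
D^2,\qquad \Delta_+=-\pa_a\pa_a,\qquad \Delta_-=-\pa_{\bar a}\pa_{\bar a}
\]
agrees with an elliptic operator on $G$. So these operators, and $D$ itself, satisfy elliptic estimates on invariant functions and have discrete spectrum there.

\begin{lemma}\label{lem:kernel}
Let $t=0$.
\begin{enumerate}
\item On invariant $S$-valued functions, $\ker(D-\lm)=\R\ep_0$.
\item On invariant $S\otimes\fm_-$-valued functions, $\ker(D+\lm)$ is spanned by $\operatorname{Re}\Psi$, where
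\begin{equation}\label{eq:Psi}
\Psi=(F_+\sigma_++F_-\sigma_-)\otimes\bar z
\end{equation}
has weight $\chi$. Here $\sigma_\pm\in S\otimes\C$ have weights $(\pm\frac12,\frac12,-\frac12;0)$, and $\bar z\in\fm_-\otimes\C$ has weight $(0;0,0,1)$. The functions $F_\pm$ are non-zero weight vectors in $V_{\mathbf j}\otimes V_{\mathbf j}$, with $\mathbf j=(j,1,0)$.
\item $\operatorname{Re}\Psi$ extends to a smooth family $\operatorname{Re}\Psi_t$ of invariant eigenvectors of $D+\lm$ of the same form. Its eigenvalue $\nu(t)$ satisfies $\nu'(0)\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a weight $k\chi+k'\rho$, with $k,k'\in\Z$. By complex conjugation we may assume that $k\geq0$. At $t=0$ we have $\al_1=1/(N-1)$ and $4\lm^2=(2N-1)^2/(N-1)$. This gives $Q=k^2\al_2(\al_1+\al_3)/\lm^2=4Nk^2$. So $D^2=\lm^2$ requires
\begin{equation}\label{eq:resonance}
\frac{2j_1(j_1+1)}{j(j+1)}+(2N-1)j_2(j_2+1)+(2N+1)j_3(j_3+1)=4Nk^2 .
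\end{equation}
If $k=0$ then $\mathbf j=0$. The function is then constant, with values in $S_0$ or in $S_0\otimes\bar\xi$, and $D=+\lm$ on it.

Let $k\geq1$. In the $S$-valued case, $k(j,1,1)$ is a weight of $V_{\mathbf j}$. So $j_2,j_3\geq k$, which contradicts \eqref{eq:resonance}. This proves 1.

In the $S\otimes\fm_-$-valued case, $k(j,1,1)$ is a weight of $V_{\mathbf j}\otimes\fm_-$. So the inequalities $j_1\geq kj$, $j_2\geq k$, $j_3\geq k$ hold with at most one exception, and the exceptional one fails by $1$. By \eqref{eq:resonance}, the exception must be $j_2$ or $j_3$. The last two terms on the left of \eqref{eq:resonance} then add up to at least $4Nk^2-2k$, with equality only for $(j_2,j_3)=(k,k-1)$. The first term is at least $2k(kj+1)/(j+1)\geq2k$, with equality only for $k=1$ and $j_1=j$. Hence $k=1$ and $\mathbf j=(j,1,0)$. Moreover $w_2-w_3=2$, $|w_2|\leq\frac32$ and $|w_3|\leq\frac12$, which forces $k'=0$.

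The space of weight $\chi$ in $V_{\mathbf j}\otimes V_{\mathbf j}\otimes S\otimes\fm_-$ is $2$-dimensional. It consists of the vectors of the form \eqref{eq:Psi}, with $F_\pm$ allowed to vanish. For every $t$, on this space $D_2=D_3=0$ and $D_1^2=\al_1j(j+1)>0$. The operator $D_1$ exchanges the two summands, while the last term of \eqref{eq:Dsplit} preserves them. So $D$ has two simple eigenvalues of opposite sign, and each eigenvector has both components non-zero. By \eqref{eq:Dsquare}, on this space
\[
D^2-\lm^2=\al_1j(j+1)-\frac{2(2N-1)(\al_1+2)}{\al_1+4N}.
\]
This vanishes at $t=0$. Its derivative with respect to $\al_1$ is $j(j+1)-4(2N-1)^2/(\al_1+4N)^2>0$. Since $\al_1'(0)\neq0$, the negative eigenvalue of $D$ crosses $-\lm$ transversally at $t=0$.

Finally, $\iota$ exchanges the weights $\pm\chi$. We can therefore normalise the eigenvector $\Psi_t$, smoothly in $t$, so that $\iota\Psi_t=\overline{\Psi}_t$. The real $\iota$-invariant elements of $\C\Psi_t\oplus\C\overline\Psi_t$ are then the multiples of $\operatorname{Re}\Psi_t$.
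\end{proof}

\subsection{Gauge fixing and linearisation}

Let $\mathcal H^k$ be the Sobolev space of invariant $H^k$ functions $G\to\fm_+\otimes\fm_-$. For invariant functions $\eta_\pm:G\to\fm_\pm$ put
\[
(\pa_+\eta_-)_{a\bar b}=\pa_a(\eta_-)_{\bar b},\qquad(\pa_-\eta_+)_{a\bar b}=\pa_{\bar b}(\eta_+)_a .
\]
Then $\pa_\pm^*\pa_\pm=\Delta_\pm$. Since $\fm_+$ generates $\fg$ and $\fm_-$ generates $\bar\fg$, the kernels of $\Delta_\pm$ consist of constants. The only vectors of $\fm_\pm$ fixed by $U$ are the multiples of $\xi$ and $\bar\xi$, and $\iota$ reverses them. So $\Delta_\pm$ is invertible on invariant $\fm_\mp$-valued functions.

Hence the $L^2$-orthogonal projections
\[
\Pi_\pm=1-\pa_\pm\Delta_\pm^{-1}\pa_\pm^*
\]
onto $\ker\pa_\pm^*$ are bounded on each $\mathcal H^k$ and depend smoothly on $t$. They preserve the Peter--Weyl blocks $(V_{\mathbf j}\otimes\fm_+)\otimes(V_{\mathbf j}\otimes\fm_-)$. On each block they are restrictions of projections acting on different factors, so they commute. We put $\Pi=\Pi_+\Pi_-$.

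We identify $h$ with the $\ep_0^\perp\otimes\fm_-$-valued function $\psi_{\bar b}=h_{a\bar b}\ga_a\ep_0$. For an $\fm_+$-valued function $\beta$ put
\[
(d_+\beta)_{cd}=\pa_c\beta_d-\pa_d\beta_c-\ip{[e_c,e_d],\beta}.
\]
The Clifford relations give $\{\frac1{12}C_{abc}\ga_a\ga_b\ga_c,\ga_e\}=-\frac12C_{ecd}\ga_c\ga_d$. Together with $D\ep_0=\lm\ep_0$, this yields
\begin{equation}\label{eq:anticomm}
(D+\lm)\psi_{\bar b}=\tfrac12(d_+h_{\bar b})_{cd}\ga_c\ga_d\ep_0-(\pa_ah_{a\bar b})\ep_0 ,
\end{equation}
where $h_{\bar b}=h_{a\bar b}e_a$. The first term on the right is orthogonal to $\ep_0$.

\begin{lemma}\label{lem:gauge}
Under this identification, $D$ preserves the image of $\Pi$, and $\operatorname{Re}\Psi_t$ lies in this image.
\end{lemma}

\begin{proof}
By \eqref{eq:anticomm}, the image of $\Pi$ consists of the invariant $\psi$ such that both $\psi$ and $D\psi$ take values in $\ep_0^\perp\otimes\fm_-$, and $\pa_{\bar b}\psi_{\bar b}=0$. These conditions are preserved by $D$, because $D^2$ preserves $\ep_0^\perp$-valued functions and $D$ commutes with $\pa_{\bar b}$.

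The eigenvector $\Psi_t$ satisfies the first two conditions, since $\sigma_\pm\perp S_0$. It satisfies the third because $\bar z$ lies in the third summand of $\bar\fg$, while $j_3=0$.
\end{proof}

\begin{lemma}\label{lem:linear}
At $(h,\ep)=(0,\ep_0)$, the derivative of $C_{\bar bcd}$ in the direction $h$ is
\begin{equation}\label{eq:Cdot}
\dot C_{\bar bcd}=-(d_+h_{\bar b})_{cd}.
\end{equation}
If $h=\Pi h$, then the derivative of $\Pi J$ in the direction $(h,\dot\ep)$ is $\frac12(D+\lm)h$, for any invariant $\dot\ep$.
\end{lemma}

\begin{proof}
Differentiating \eqref{eq:Ch} gives $\dot C_{\bar bcd}=h_{a\bar b}\ip{[e_a,e_c],e_d}-\pa_ch_{d\bar b}+\pa_dh_{c\bar b}$, which is \eqref{eq:Cdot}. Since $\nabla\ep_0=0$, we get from \eqref{eq:anticomm} that
\[
\dot J_{a\bar b}=-\ip{\ga_a\ep_0,\ \pa_{\bar b}\dot\ep+\tfrac14\dot C_{\bar bcd}\ga_c\ga_d\ep_0}
=\tfrac12\ip{\ga_a\ep_0,(D+\lm)\psi_{\bar b}}-\pa_{\bar b}\ip{\ga_a\ep_0,\dot\ep}.
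\]
The last term lies in the image of $\pa_-$, so $\Pi$ annihilates it. Now apply Lemma \ref{lem:gauge}.
\end{proof}

\section{Bifurcation of strong $\rmG_2T$-structures}\label{sec:bifurcation}

We use the theorem of Crandall and Rabinowitz in the following form.

\begin{theorem}[{\cite[Theorem 1.7]{CR}}]\label{thm:CR}
Let $\mathcal X,\mathcal Y$ be Banach spaces, and let $\mathcal F$ be a smooth map from a neighbourhood of $(0,0)\in\R\times\mathcal X$ to $\mathcal Y$ with $\mathcal F(t,0)=0$. Put $\mathcal A(t)=\pa_h\mathcal F(t,0)$. Suppose that $\ker\mathcal A(0)=\R h_0$ with $h_0\ne0$, that $\operatorname{im}\mathcal A(0)$ is closed of codimension one, and that $\mathcal A'(0)h_0\notin\operatorname{im}\mathcal A(0)$. Then there is a continuous curve $(t(s),h(s))$ of zeros of $\mathcal F$, with $t(0)=0$ and $h(s)=sh_0+o(s)$.
\end{theorem}

Let $h_0$ be the element corresponding to $\operatorname{Re}\Psi$ in Lemma \ref{lem:kernel}.

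\begin{theorem}\label{thm:branch}
There is a sequence $s_k\to0$, with $s_k>0$, and there are admissible $t_k\to0$, smooth invariant functions $h_k,\ep_k$ and real numbers $\lm_k$, such that for $(t,h,\ep)=(t_k,h_k,\ep_k)$ we have
\[
J=0,\qquad D_{t_k,h_k}\ep_k=\lm_k\ep_k .
\]
Moreover $h_k/s_k\to h_0$ and $\ep_k\to\ep_0$ in $C^2$, and $\lm_k\to\lm(0)>0$.
\end{theorem}

\begin{proof}
Since $\dim G=9$, the space $H^6(G)$ is an algebra and $H^7(G)\subset C^2(G)$. So $D_{t,h}\ep$ and $J$ are smooth $H^6$-valued functions of $t$ and of $h,\ep\in H^7$.

\emph{Step 1: the eigenspinor.} Consider the equation $(D_{t,h}-\lm')\ep=0$ for $\lm'\in\R$ and an invariant $\ep$ with $\ep-\ep_0$ orthogonal to $\ep_0$ in $L^2$. Its linearisation in $(\ep,\lm')$ at $t=0$, $h=0$ is
\[
(\dot\ep,\dot\lm)\mapsto(D-\lm)\dot\ep-\dot\lm\ep_0 .
\]
This is an isomorphism, by Lemma \ref{lem:kernel} and the symmetry of $D$. The implicit function theorem gives smooth maps $\ep(t,h)\in H^7$ and $\lm(t,h)\in\R$ solving the equation. By uniqueness, $\ep(t,0)=\ep_0$. We write $J(t,h)$ for the value of $J$ at $(t,h,\ep(t,h))$.

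\emph{Step 2: the projected equation.} Let $\Lambda=(1+\Delta_G)^{1/2}$, where $\Delta_G$ is the Laplacian of a fixed bi-invariant metric. This is an isomorphism $\mathcal H^7\to\mathcal H^6$ which commutes with $\Pi$. Define
\[
\mathcal F(t,h)=\Pi J(t,\Pi h)+(1-\Pi)\Lambda h\in\mathcal H^6,\qquad h\in\mathcal H^7 .
\]
Then $\mathcal F(t,0)=0$. The zeros of $\mathcal F$ satisfy $h=\Pi h$ and $\Pi J(t,h)=0$. By Lemma \ref{lem:linear},
\[
\mathcal A(t)=\tfrac12(D+\lm)\Pi+(1-\Pi)\Lambda .
\]
This operator is $L^2$-symmetric, preserves the Peter--Weyl blocks and satisfies an elliptic estimate. By Lemmas \ref{lem:kernel} and \ref{lem:gauge}, $\ker\mathcal A(0)=\R h_0$. Hence $\operatorname{im}\mathcal A(0)$ is the $L^2$-orthogonal complement of $h_0$ in $\mathcal H^6$. Differentiating $\mathcal A(t)\operatorname{Re}\Psi_t=\frac12\nu(t)\operatorname{Re}\Psi_t$ gives
\[
\ip{\mathcal A'(0)h_0,h_0}_{L^2}=\tfrac12\nu'(0)\|h_0\|_{L^2}^2\neq0 .
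\]
So Theorem \ref{thm:CR} provides a curve $(t(s),h(s))$ of zeros.

For each small $s_0>0$, the set $t([0,s_0))$ is an interval containing $0$. Either it equals $\{0\}$, or it contains a non-zero admissible number. Since $0$ is admissible, in both cases $t(s)$ is admissible for some $s\in(0,s_0)$. We can therefore choose $s_k\to0$, $s_k>0$, with $t_k=t(s_k)$ admissible. We put $h_k=h(s_k)$, $\ep_k=\ep(t_k,h_k)$ and $\lm_k=\lm(t_k,h_k)$.

\emph{Step 3: the full equation.} We drop the index $k$. Since $\Pi J=0$, we have
\[
J=\pa_+\eta_-+\pa_-\eta_+,\qquad \eta_-=\Delta_+^{-1}\pa_+^*J,\qquad\eta_+=\Delta_-^{-1}\pa_-^*\Pi_+J .
\]
The function $\hat\eta=\eta_++\eta_-$ is invariant, and $\|\hat\eta\|_{H^1}\leq c\|J\|_{L^2}$. Here and below $c$ is independent of $k$.

Apply \eqref{eq:noether} on $M_t$ to the section $\eta=R\hat\eta$. That identity extends by approximation to $h,\ep\in H^7$ and $\hat\eta\in H^1$, and its right hand side vanishes by Step 1. By \eqref{eq:bracket},
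\[
\ip{[\eta,Re_a],Re_{\bar b}}=Z_a(\eta_-)_{\bar b}+Z_{\bar b}(\eta_+)_a+C(\hat\eta,e_a,e_{\bar b}).
\]
At $h=0$ the last term vanishes and $Z_A=\pa_A$. So this expression differs from $J_{a\bar b}$ by at most $c\|h\|_{C^1}(|\hat\eta|+|d\hat\eta|)$. It follows that
\[
\|J\|_{L^2}^2\leq c\|h\|_{C^1}\|J\|^2_{L^2}.
\]
Hence $J=0$ for large $k$.

\emph{Step 4: regularity.} The pair $(h,\ep)$ is a $C^2$ solution of a first order quasilinear system with smooth coefficients. The system consists of $J=0$, the eigenvalue equation, $\pa_\pm^*h=0$, and the equations expressing $\fk$-invariance. We check that its symbol is injective at $(0,\ep_0)$.

For a covector $\zeta$ which does not annihilate $\pa(\fk)$, this follows from the invariance equations. Otherwise, by \eqref{eq:transverse}, its components $\zeta_\pm\in\fm_\pm$ are both non-zero. Let $(\psi,\dot\ep)$ lie in the kernel of the symbol. The gauge condition gives $\zeta_{\bar b}\psi_{\bar b}=0$. The eigenvalue equation gives $\zeta_+\cdot\dot\ep+\frac12\zeta_{\bar b}\psi_{\bar b}=0$. So $\dot\ep=0$. By the formula for $\dot J$ in Lemma \ref{lem:linear}, the component of $\zeta_+\cdot\psi$ in $\ep_0^\perp$ vanishes. By the condition $\pa_+^*h=0$, so does its component along $\ep_0$. Hence $\psi=0$.

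Injectivity of the symbol is an open condition. So for large $k$ the system is overdetermined elliptic at $(h_k,\ep_k)$, and $h_k,\ep_k$ are smooth.
\end{proof}

For large $k$ the spinor $\ep_k$ has no zeros. By Proposition \ref{prop:variational}, it defines a strong $\rmG_2T$-structure $\vp_k$ on $M_{t_k}$.

\section{Holonomy and torsion of the new structures}\label{sec:holonomy}

\begin{proposition}\label{prop:holonomy}
For large $k$, the characteristic connection of $\vp_k$ has holonomy $\rmG_2$.
\end{proposition}

\begin{proof}
The functions $F_\pm$ of \eqref{eq:Psi} have highest weight $j>0$ for the first summand of $\bar\fg$. So neither of the real analytic functions $\pa_{\bar p_1}F_\pm$ vanishes identically. Fix $g\in G$ at which both are non-zero.

Let $\fh_k\subset\mathfrak{so}(\fm_+)$ be the holonomy algebra at the image of $g$ in $M_{t_k}$. It annihilates $\ep_k(g)$, and it contains the values at $g$ of the curvature $\Omega_k$ of the form $\omega_k$ in \eqref{eq:omega}. Suppose that $\dim\fh_k<14$ for infinitely many $k$. Along a subsequence, the $\fh_k$ converge in a Grassmannian to a proper subalgebra $\fh\subset\fg_2$. Since $\Omega_k$ converges to the curvature in Proposition \ref{prop:explicit}, we have $\ft\subset\fh$.

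Let $\bar x=\bar p_1$ and $\bar y\in\{\bar p_3,\bar q_3\}$. We have
\[
\Omega_k(Z_{\bar x},Z_{\bar y})=Z_{\bar x}\omega_k(Z_{\bar y})-Z_{\bar y}\omega_k(Z_{\bar x})+[\omega_k(Z_{\bar x}),\omega_k(Z_{\bar y})]-\omega_k([Z_{\bar x},Z_{\bar y}]).
\]
Since $\bar x$ and $\bar y$ commute, $[Z_{\bar x},Z_{\bar y}]=O(s_k)$. Also $\omega_k$ differs by $O(s_k)$ from the $\ft$-valued form belonging to $(t_k,0)$. So the last term is an element of $\ft$ of size $O(s_k)$, up to an error $O(s_k^2)$.

Next, $\omega_k(Z_{\bar b})=s_k\dot C_{\bar b}+o(s_k)$ in $C^1$, where $\dot C_{\bar b}$ is given by \eqref{eq:Cdot} with $h=h_0$. We have $\dot C_{\bar x}=0$, because $(h_0)_{\bar x}=0$. Dividing by $s_k$, passing to a further subsequence and using $\ft\subset\fh$, we obtain
\[
A_{\bar y}:=(\pa_{\bar p_1}\dot C_{\bar y})(g)\in\fh .
\]

We now compute $A_{\bar y}\xi$. Comparing $\ft$-weights, we can write $\sigma_+=z_3\cdot\ep_0$ and $\sigma_-=z_2\cdot\ep_0$. Here $z_3\in P_3\otimes\C$ has weight $w=(0,0,-1)$, and $z_2\in P_2\otimes\C$ has weight $w=(0,1,0)$. Thus
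\[
h_0=\operatorname{Re}\big((F_+z_3+F_-z_2)\otimes\bar z\big),
\]
where $F_+z_3$ has weight $w=(-1,1,-1)$ and $F_-z_2$ has weight $w=(0,2,0)$. As $h_0$ has no component along $\xi$, formula \eqref{eq:Cdot} gives $\dot C_{\bar y}\xi=-(\pa_\xi+\ad_\xi)(h_0)_{\bar y}$. The operator $\pa_\xi+\ad_\xi$ acts on the weight $w$ by $\sqrt{-1}\sum_i\al_iw_i/2\lm$. So the vectors $A_{\bar p_3}\xi$ and $A_{\bar q_3}\xi$ have the same real span as the real and imaginary parts of
\[
(\al_2-\al_1-\al_3)\,(\pa_{\bar p_1}F_+)(g)\,z_3+2\al_2\,(\pa_{\bar p_1}F_-)(g)\,z_2 .
\]
Both coefficients are non-zero, since $\al_3>\al_2$. Hence $\fh\xi$ projects non-trivially to $P_2$ and to $P_3$.

Since $\fh\supset\ft$, it is the sum of $\ft$ and some of the six real root planes of $\fg_2$. The $\ft$-equivariant map $A\mapsto A\xi$ annihilates the long root planes and sends the three short ones isomorphically to $P_1,P_2,P_3$. So $\fh$ contains two distinct short root planes. These generate $\fg_2$, which is a contradiction.

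Thus $\dim\fh_k=14$ for large $k$. As $M_{t_k}$ is simply connected, the holonomy group is $\rmG_2$.
\end{proof}

\begin{proposition}\label{prop:torsion}
For large $k$, the structure $\vp_k$ has constant $\tau_0\neq0$, and its Lee form is exact and not identically zero.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:variational}, $\tau_0=\pm\frac{12}7\lm_k\neq0$ and $\theta=\pm df_k$, where $e^{-f_k}=|\ep_k|^2\mu/\vol$. It remains to show that $f_k$ is not constant.

The vectors $Z_{\bar a}$ project to an orthonormal basis on $M_{t_k}$. So the lift of $e^{-f_k}$ to $G$ is a constant multiple of
\[
|\ep_k|^2\,\big|\det(Z_{\bar1},\dots,Z_{\bar7},\pa_{\kappa_1},\pa_{\kappa_2})\big| .
\]
Here $\kappa_1,\kappa_2$ is a basis of $\fk$ depending continuously on $t$, and the determinant is taken with respect to the Haar measure. This function converges uniformly to its value at $(t,h,\ep)=(0,0,\ep_0)$, so it suffices to show that the limit is not constant.

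Trivialise $TG$ by $\bar\fg$, so that $\pa_{(x,\bar x)}$ corresponds to $\bar x-\mathrm{Ad}_gx$. The limit is a constant multiple of the absolute value of the determinant of $\fk\to\bar\fg/\fm_-$. At $t=0$ we have $r_1=0$, and $(r_2,r_3)$ are coordinates on $\fk$. The map is
\[
(r_2,r_3)\mapsto(r_2-b_2l_2,\ r_3-b_3l_3),
\]
where $b_i\in[-1,1]$ is the cosine of the angle between $E^i_3$ and $\mathrm{Ad}_gE^i_3$. The coefficient of $b_2b_3$ in its determinant is non-zero, because $l_2$ and $l_3$ are linearly independent. So the limit is not constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For each $j\geq2$ take $(M_{t_k},\vp_k)$ with $k$ large. Propositions \ref{prop:holonomy} and \ref{prop:torsion} give 1 and 2. If $\Ric^T$ vanished, then $\theta$ would be a non-zero parallel $1$-form by Theorem \ref{thm:FF}. This contradicts 1, so 3 holds.

By Lemma \ref{lem:topology}, the divisibility of $p_1$ in $H^4\cong\Z$ is finite and at least $8N$. This bound tends to infinity with $j$. So infinitely many diffeomorphism types occur.
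\end{proof}

\textbf{Future questions:} Our argument does not determine the function $t(s)$, so it does not say which of the manifolds $M_t$ near $t=0$ carry the new structures. If $t(s)$ is not identically zero for small $s$, then all admissible $t$ sufficiently close to $0$, on at least one side, occur. Otherwise $M_0$ carries a one-parameter family of solutions. We also do not know whether a compact strong $\rmG_2T$-manifold with $T_\vp\neq0$ can have both holonomy $\rmG_2$ and $\Ric^T=0$. By Theorem \ref{thm:FF}, such a structure would be co-closed.

\end{document}
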